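\documentclass[prb,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{{\cal E}}
\newcommand{\cR}{{\cal R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Proof of an Anderson transition for vector elastic waves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a fully vectorial model of a three-dimensional (3D) disordered solid undergoes an Anderson transition. The model is an elastic lattice with an arbitrary ratio $c_p/c_s>1$ of compressive and shear speeds, loaded with dilute random mass-spring resonators. At fixed disorder and in the infinite medium, its spectrum is almost surely purely absolutely continuous in a frequency window where both types of waves propagate, and pure point at high frequencies. The extended states follow from a finite-scale criterion on the scattering matrix of the resonators that makes no reference to the polarization of the wave.
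\end{abstract}

\maketitle

\section{Introduction}

Disorder can turn the normal modes of a medium from extended into localized \cite{anderson58}. In three dimensions (3D) the two kinds of modes are expected to occupy different frequency ranges, and ultrasound in elastic networks has provided some of the clearest evidence for this transition \cite{hu08}. Elastic waves, however, have three polarizations and two speeds, which every scattering event mixes. Polarization is known to matter, since it suppresses the localization of light by point scatterers \cite{skip14}. Skipetrov and Beltukov \cite{sb18} therefore studied two vector models of elastic waves numerically. They found a transition in both, with a critical exponent compatible with the orthogonal class. Field theory \cite{john83} and further simulations \cite{mossa26} give a similarly nonrigorous picture of classical waves.

Mathematical results for classical waves concern the localized side. Localization near band edges is established in a framework that includes elasticity \cite{klein04}, and random crystals of acoustic and elastic resonators have been analyzed recently \cite{ammari26,feng26}. A transition also requires extended states. On $\ZZ^3$ these have been obtained only this year, in a preprint by OpenAI \cite{openai26} on the scalar Anderson model with a weak uniform potential; a proof of diffusion based on it is proposed in Ref.~\cite{gao26}. We know of no such result for a vector wave.

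In this paper we prove the existence of both phases for vector elastic waves. Our model combines the lattice and the resonant point scatterers that appear separately in Ref.~\cite{sb18}. No result of Ref.~\cite{openai26} is used, but several main devices of our multiscale argument appeared there first. These are the control of fourth powers and of the network formed by squared matrix elements, updates in random order, the postponement of failed regions, their removal by means of regularized projection weights, and the counting of separated failures. Three ingredients are different here. Lorentzian disorder lets us eliminate scatterers exactly, with no self-consistent equation to restore at each scale. The induction becomes a criterion for a general symmetric unitary matrix and needs only a lower bound on the network. Finally, the criterion is verified in the presence of two wave speeds and mode conversion.

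\section{A lattice model with resonant scattering}

\subsection{Derivation of the model}

The host is the staggered-grid discretization of an isotropic elastic medium of unit density. Its dynamical matrix $D$ acts on $\ell^2(\ZZ^3;\mathbb C^3)$ and has the symbol
\begin{equation}
D(\mathbf k)=c_s^2|\mathbf d|^2+(c_p^2-c_s^2)\,\mathbf d\,\mathbf d^*,\qquad d_\alpha=e^{ik_\alpha}-1 .
\end{equation}
It is real, symmetric and of finite range, with spectrum $[0,12c_p^2]$. An index $i,j,k$ will denote a site together with a Cartesian axis.

At each index $k$ of a periodic set $X$ we attach a mass $m_k$, which moves along that axis, by a spring of stiffness $\kappa_k$. The squared frequencies $E=\omega^2$ form the spectrum of
\begin{equation}
H=D\oplus0+\sum_{k\in X}\kappa_k|\psi_k\rangle\langle\psi_k|,\qquad \psi_k=e_k\oplus(-m_k^{-1/2}e_k).
\end{equation}
The vector $\psi_k$ measures the elongation of spring $k$. The operator $H$ is a bounded perturbation of a direct sum of $2\times2$ blocks and hence is self-adjoint. The solid is stable, and a rigid translation costs no energy.

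Fix a frequency $\omega_0$ and a small $\eta>0$. We take
\begin{equation}
\frac1{\kappa_k}=\frac{U_k+\xi_k^+}{\eta},\qquad \frac1{m_k\omega_0^2}=\frac{U_k+\xi_k^-}{\eta},
\end{equation}
where the $U_k$ are uniform on $[1,2]$, the $\xi_k$ are standard Lorentzian (Cauchy) variables with positive and negative parts $\xi_k^\pm$, and all are independent. Eliminating the mass $m_k$ produces a potential $1/\chi_k(E)$ in the host, with the compliance
\begin{equation}
\chi_k(E)=\frac1{\kappa_k}-\frac1{m_kE}=\frac{(1-t)U_k+\xi_k^+-t\xi_k^-}{\eta},\qquad t=\frac{\omega_0^2}{E}.
\label{chi}
\end{equation}

\begin{theorem}\label{main}
Let $c_p>c_s>0$ and $0<\omega_0<2c_s$. For every sufficiently small $\eta$ there are a periodic set $X$ and an open interval $I\ni\omega_0^2$ such that, almost surely:

(i) The spectrum of $H$ contains $I$ and is purely absolutely continuous there. The spectral measure of every $\psi_k$ is equivalent to the Lebesgue measure on $I$.

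(ii) The spectrum of $H$ above $12c_p^2+1$ is nonempty and pure point.
\end{theorem}

A typical dilute hard-core arrangement in a large period, with the three axes equally represented, can serve as $X$ (Lemma~\ref{initial}). The second sentence of (i) shows that the extended modes excite every resonator. They are not waves that avoid the disorder through their polarization.

\subsection{Scattering matrix of the resonators}

Replace every resonator by an absorbing potential $-i\eta$, which we call an open \emph{port}. The matrix
\begin{equation}
S=1+2i\eta\,[(D-E-i\eta1_X)^{-1}]_{XX}
\label{smatrix}
\end{equation}
is symmetric and unitary. Restoring the resonators in a set $F$ \emph{closes} these ports with reflection phases $z_k=(1+i\eta\chi_k)/(1-i\eta\chi_k)$. Let $Z$ be diagonal, equal to $z_k$ on $F$ and to zero elsewhere. By the resolvent identity, the scattering matrix of the remaining ports is the restriction of
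\begin{equation}
R=S(1-ZS)^{-1}=S+S_{\cdot F}(Z^{-1}-S_{FF})^{-1}S_{F\cdot}.
\label{closing}
\end{equation}
It is again symmetric and unitary, and closings can be performed in any order. From $R=S(1+ZR)$ we get the Ward identity
\begin{equation}
\|1_{\rm open}Rv\|^2=\|v\|^2+2\re\langle v,ZRv\rangle .
\label{ward}
\end{equation}

At $E=\omega_0^2$ the phases are uniform, as is familiar for Lorentzian disorder \cite{lloyd69,brouwer95}. By Eq.~(\ref{chi}), their density tends uniformly to a constant as $E\to\omega_0^2$. Put $T_{ij}=|R_{ij}|^2$ and $d_k=1-T_{kk}$. Closing one more port $k$ changes $R_{ij}$ by $wR_{ik}R_{kj}$, where $w=z_k/(1-z_kR_{kk})$. For a uniform phase, $\EE w=0$, $\EE|w|^2=1/d_k$ and $|w|\le2/d_k$. Hence, on the ports that stay open,
\begin{equation}
T_{ij}\to T_{ij}+\frac{T_{ik}T_{kj}}{d_k}+\zeta^k_{ij},\qquad
\zeta^k_{ij}=2\re(wR_{ik}\bar R_{ij}R_{kj})+\Big(|w|^2-\frac1{d_k}\Big)T_{ik}T_{kj}.
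\label{update}
\end{equation}
This is the elimination of a node from a resistor network, plus a noise of zero mean.

\section{Scaling analysis of the scattering matrix}
\label{sec:scaling}

\subsection{A criterion of delocalization}

In this section $S$ is any symmetric unitary matrix on a set of ports in $\ZZ^3$, and $P_{ij}=|S_{ij}|^2$. We distinguish a finite set $A$ of \emph{active} ports and a \emph{probe} $o\notin A$. Distances are measured in the maximum norm.

Tile $\ZZ^3$ by cubic cells $Q$ of side $\ell$, each with $N$ \emph{slots}. The active ports occupy distinct slots of their cells. A real function $u$ on $A$ is extended by zero to all other ports and slots, and $\bar u_Q$ is its mean over the slots of $Q$. A \emph{box} $\Omega$ is a cubic union of cells, and $3\Omega$ is the concentric box of triple side. Define
\[
\cE_\Omega(u)=\sum_{i,j\in\Omega}P_{ij}(u_i-u_j)^2,\quad
\cR_\Omega(u)=\frac1N\sum_{i\sim j}(u_i-u_j)^2,\quad
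\|u\|_\Omega^2=\cR_\Omega(u)+N\max_{Q\subset\Omega}\bar u_Q^2 .
\]
The first sum runs over ports. The second runs over pairs of slots in equal or adjacent cells of $\Omega$. Without a subscript, $\cE(u)=2\langle u,(1-P)u\rangle$ is the sum over all ports.

Fix small absolute constants $\theta$ and $a$, and put $b=600/a$. We call the system \emph{regular} with parameter $q$ if the following conditions hold, with $N\ge1/q$, $\gamma\ge q^a$, $h\in2\ell\mathbb N$ and $h\le L\le q^{-2b}$.
\begin{itemize}
\item[(S1)] $\sum_{j\in A\cup\{o\},\,j\ne i}P_{ij}^2\le q$ for all $i\in A\cup\{o\}$.
\item[(S2)] $\cR_\Omega(u)\le\gamma^{-1}\cE_{3\Omega}(u)+\theta\|u\|^2_{3\Omega}$ for all $u$ and all boxes of side $h$.
\item[(S3)] $\|e^fSe^{-f}\|\le2$ for all bounded real $f$ with Lipschitz constant ${\rm Lip}f\le1/L$.
\end{itemize}
Thus each port radiates into many others, the network is three-dimensionally connected, and its \emph{range} $L$ is finite. Applied to $u=e_i$, condition (S2) gives $1-P_{ii}\ge c\gamma$ on $A$.

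\begin{theorem}\label{criterion}
For each sufficiently small $q$ there is $\delta>0$ with the following property. Let the system be regular, with $\gamma\ge q^{a/2}$ and $L\le q^{-b}$. Close all ports of $A$ with independent phases whose densities relative to the uniform law lie in $[1-\delta,1+\delta]$. Then, whatever the size of $A$, the element $S_{oo}$ changes by at most $q^{1/3}$ with probability at least $1/2$.
\end{theorem}

Throughout the proof $c$ and $C$ are absolute constants, $\Lambda=q^{-a}$, and $x\prec y$ means $x\le\Lambda^Cy$. We choose $a$ so small that all these factors are below $q^{-1/1000}$, and then take $q$ small. We need three standard tools.

\emph{Boxes.} The resistance between any two vertices of a cube of $\ZZ^3$ is bounded, so $N(\bar u_Q-\bar u_{Q'})^2\le C\cR_\Omega(u)$ for all $Q,Q'\subset\Omega$. Splitting $u$ into cell means and fluctuations gives, for $\delta_i\geq0$,
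\begin{align}
&\sum_{i\in\Omega}\delta_iu_i^2\le C\Big(\max\delta_i+\frac1N\sum_{i\in\Omega}\delta_i\Big)\|u\|_\Omega^2,\label{box1}\\
&\|u\|_\Omega^2\le C\cR_\Omega(u)\quad\text{if $u$ vanishes on $N/100$ slots of $\Omega$.}\label{box2}
\end{align}

\emph{Range.} Condition (S3) gives $\|1_YS1_{Y'}\|\le2e^{-{\rm dist}(Y,Y')/L}$. By the Schwarz lemma, both $\|e^fSe^{-f}-S\|$ and $\|[S,f]\|$ are at most $3L\,{\rm Lip}f$ when ${\rm Lip}f\le1/L$. Conjugation by $e^f$ commutes with closing. Hence a closing with $\|(Z^{-1}-S_{FF})^{-1}\|\le M$, where $M\geq1$, leaves a matrix of range $CM^2L$, and the whole of $R$ decays exponentially on that scale.

\emph{Random order.} Let at most $e^\lambda$ items, $\lambda\geq1$, be processed in uniformly random order. Given the past, let $X_k$ be the random matrix increment that item $k$ would produce if it came next. Suppose that, with sums over unprocessed items,
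\begin{equation}
\|X_k\|\le v,\quad\Big\|\sum_k\EE X_k\Big\|\le v,\quad\Big\|\sum_k\EE X_kX_k^*\Big\|\le v^2,\quad\Big\|\sum_k\EE X_k^*X_k\Big\|\le v^2 .
\label{freedman}
\end{equation}
Then all partial sums have norm at most $C\lambda v$, except with probability $e^{-\lambda}$ times the sum of the matrix dimensions. Indeed, the total drift and the predictable variation exceed $v$ and $v^2$ by at most a harmonic sum, and the matrix Freedman inequality \cite{tropp11} applies. Its use for network elimination goes back to Ref.~\cite{kyng16}.

\subsection{Choice of the surviving ports}

One scaling step keeps $n$ slots in each cell and merges $K^3$ cells into one, where
\[
K=\lceil\Lambda^{10}\rceil,\quad n=\lfloor N/K^2\rfloor,\quad\ell'=K\ell,\quad N'=K^3n,\quad h'=L'=2K\ell\lceil L/q\ell\rceil .
\]
Primes refer to the new cells. Let $W$ be the set of ports in the kept slots and $W_o=W\cup\{o\}$. For a new box $\Omega$ of side $L'$ and an old cell $Q_0\subset\Omega$, put
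\[
\varphi_i=e^{-\Lambda\,{\rm dist}(i,\Omega)/L'},\quad
\cE_\varphi(u)=\sum_{i,j}\varphi_i\varphi_jP_{ij}(u_i-u_j)^2,\quad
\|u\|_*^2=\cE_\varphi(u)+\sum_{i\in W\cap Q_0}u_i^2 .
\]
Let $P^\circ$ be the off-diagonal part of $P$ on $A\cup\{o\}$. Define
\[
Y=P^\circ+P^\circ\big[1+(K\Lambda)^{-2}-P_{AA}\big]^{-1}P^\circ,
\]
with the entries at distances above $3L'$ set to zero.

\begin{lemma}\label{choice}
The slots can be chosen so that, for all $u$ and $\Omega$:

(a) $\|u\|^2\le CK^2\gamma^{-1}\cE(u)$ if $u=0$ on $W$.

(b) $\cR'_\Omega(u|_W)\le C\gamma^{-1}\cE_\varphi(u)$.

(c) $\sum\delta_i\varphi_i^2u_i^2\le C\epsilon\gamma^{-1}\|u\|_*^2$ if $0\le\delta_i\le\epsilon$, $\sum\delta_i\le1$ and $\epsilon\ge1/n$.

(d) $\sum_{j\in W_o,\,j\ne i}Y_{ij}^2\le q\Lambda^4/K$ for $i\in W_o$.
\end{lemma}

\begin{proof}
We first remove the error term of (S2) by discarding a few slots. Cover $\ZZ^3$ by boxes $\Omega_x$ of side $h$ and spacing $h/2$, labeled by $x\in\ZZ^3$. Let $\cR^x$ and $\cE^x$ be the sums of $\cR_{\Omega_y}$ and of $\cE_{3\Omega_y}$ with weights $e^{-|y-x|_1}$, and let $t(u)$ be the mean of $u$ on a fixed cell of $\Omega_x$. The resistance bound and the Poincar\'e inequality for an exponential weight bound the same weighted sum of $\|u\|^2_{3\Omega_y}$ by $C(\cR^x+Nt^2)$. Summing (S2) therefore gives $\cR^x\le C\gamma^{-1}\cE^x+C\theta Nt^2$. For small $\theta$, Eq.~(\ref{box2}) yields
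\begin{equation}
\cR^x(u)\le C\gamma^{-1}\cE^x(u)\quad\text{if $t(u)=0$ or $u$ vanishes on $N/100$ slots of $\Omega_x$.}
\label{exact}
\end{equation}

If $t\equiv0$, we discard nothing. Otherwise let $g$ minimize $\cE^x$ under the condition $t(g)=1$; we may take $g\ge0$. Discard the $\lceil N/100\rceil$ slots of $\Omega_x$ where $g$ is smallest, and let $s$ be the largest discarded value. Equation (\ref{exact}) applies to $(g-s)^+$, which equals $g-s$ on the other slots of $\Omega_x$. Any $u$ can be written as $t(u)g+v$, with $t(v)=0$ and $\cE^x(u)=t(u)^2\cE^x(g)+\cE^x(v)$.

Call the slots that are never discarded the \emph{core}. Each cell has at least $N/2$ of them. Let $\hat u_i$ be the mean of $u$ over the core of the cell of $i$. Then
\begin{equation}
\cR^{\rm core}_{\Omega_x}(u)\le C\gamma^{-1}\cE^x(u),\qquad
\sum_{i\in\Omega_x}[(u_i-2\hat u_i)^+]^2\le C\gamma^{-1}\cE^x(u)\quad\text{for }u\ge0 .
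\label{core}
\end{equation}
The first inequality, in which $\cR$ is restricted to core slots, has just been proved. It implies the second one on the core. For the at most $N$ other slots, note that the $\lceil N/100\rceil$th smallest value $s$ of $u$ in $\Omega_x$ is at most $2\hat u_i$, and apply Eqs.~(\ref{box1}), (\ref{box2}) and (\ref{exact}) to $(u-s)^+$. We can sum Eq.~(\ref{core}) over $x$, with weight $1$ or $\varphi^2$, and obtain $C\cE$ or $C\cE_\varphi$ in place of $\cE^x$.

Now take any $n$ core slots in each cell. In (a) and (c) we may assume $u\ge0$. The second inequality of Eq.~(\ref{core}) gives
\begin{equation}
\|u\|^2\le C\gamma^{-1}\cE(u)+CN\sum_Q\hat u_Q^2 .
\label{coarse}
\end{equation}
If $u=0$ on $W$, the first gives $n\sum\hat u_Q^2\le C\gamma^{-1}\cE(u)$, and (a) follows. Statement (b) follows from the Poincar\'e inequality for $\hat u$ on a pair of adjacent new cells, because $nK^2\le N$.

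The sum in (c) is at most $C\epsilon\gamma^{-1}\cE_\varphi+8\max\varphi^2\hat u^2$. The resistance bound, used in the smallest box concentric with $\Omega$ that contains $\Omega$ and $Q$, gives $\varphi^2\hat u_Q^2\le2\hat u_{Q_0}^2+C\cE_\varphi/\gamma N$ on $Q$. Since $n\hat u_{Q_0}^2\le C\gamma^{-1}\|u\|_*^2$, (c) follows.

It remains to arrange (d). Applying the Poincar\'e inequality to blocks of $s^3$ cells in Eq.~(\ref{coarse}), we obtain the Nash inequality
\[
\|u\|^2\le Cs^2\gamma^{-1}\cE(u)+Cqs^{-3}\|u\|_1^2,\qquad s\ge1 .
\]
Let $f=1_AP^\circ e_i$, so that $\|f\|_1\le1$ and $\|f\|^2\le q$. Optimizing over $s$ shows that $\phi(t)=\|e^{-t(1-P_{AA})}f\|^2$ obeys $\dot\phi\le-c\gamma\phi(\phi/q)^{2/3}$. Thus $\phi\le Cq(\gamma t)^{-3/2}$, and integration over $t$ gives $\|Ye_i\|^2\le y:=qK\Lambda^3$.

Mark the core slots independently with probability $\varpi=16/K^2$. Define the load of a port $i$ as the sum of $Y_{ij}^2$ over marked ports $j\ne i$; empty slots have no load. The total load of the marked slots of a cell has mean at most $\varpi^2Ny$. The squared influences of the single marks on it sum to at most $4Ny^2$. By the bounded-difference inequality, the cell has at least $4N/K^2$ marked slots with total load at most $2\varpi^2Ny$, except with probability $2e^{-cN/K^8}$.

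Each exceptional event depends on at most $q^{-Cb}$ others. The load of $o$ exceeds $4\varpi y$ with probability at most $1/4$. By the asymmetric Lov\'asz local lemma, with weight $1/2$ for this last event, some marking avoids all these events. Keep the $n$ marked slots of smallest load in each cell. Their loads are at most $C\varpi y$, and so is $Y_{io}^2$. This proves (d).
\end{proof}

\subsection{Closing the ports of one box}

\begin{lemma}\label{onebox}
Let $\Omega$ be a new box of side $L'$. Close a set $F\subset(A\setminus W)\cap3\Omega$ with independent uniform phases. With probability at least $1-e^{-\Lambda/2}$:

(i) $\|(Z^{-1}-S_{FF})^{-1}\|\le2q^{-1/10}$, and $|R_{oo}-S_{oo}|\le q^{0.48}$ if $o\in3\Omega$.

(ii) $\sum_{j\in W_o\cap3\Omega,\,j\ne i}T_{ij}^2\le q/2\Lambda$ for $i\in W_o\cap3\Omega$.

(iii) $\cR'_\Omega(u)\le C\gamma^{-1}\cE^T_\varphi(u)+q^{1/6}\|u\|'^{\,2}_\Omega$ for $u$ supported in $W\cap3\Omega$, where $\cE_\varphi^T$ is formed with $T$.
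\end{lemma}

\begin{proof}
Close $F$ in random order. In Steps 1--4, all matrices are restricted to $V=(A\cup\{o\})\cap3\Omega$. Indices of $T$ and $\zeta^k$ are open ports, $\zeta^k$ vanishes in row and column $k$, and $k$ runs over the part $F_t$ of $F$ that is still open.

Let $\tau=(1-P_{FF})^{-1}\mathbf 1$ on $F$ and $\tau=0$ elsewhere. Lemma~\ref{choice}(a) gives $0\le\tau\le CK^2\gamma^{-1}\ln(2|V|)\prec1$. Put $y=(1-T)\tau$ and $\rho_i=\|Re_i\|^2$, where the norm includes the closed ports. We stop the process just after the first violation of any of the conditions
\begin{equation}
\sum_{j\ne i}T_{ij}^2\le q^{0.98},\quad|R_{ii}-S_{ii}|\le q^{0.48},\quad\|R\|\le q^{-1/10},\quad y_k\ge\tfrac12,\quad\rho_k\le2y_k,
\label{boot}
\end{equation}
or of one more condition stated in Step 5. We apply Eq.~(\ref{freedman}) with $\lambda=\Lambda$ to $q^{-Cb}$ stopped sums. It suffices to show that no violation occurs when all these sums obey the resulting bounds.

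Put $\epsilon=3q^{0.48}$. Before the stop, $d_k\ge c\gamma$, $|w|\prec1$, and the rows of $T^\circ=T-{\rm diag}(P_{ii})$ have norm at most $\epsilon$. The matrix $\Gamma=(1-T_{F_tF_t})^{-1}$ is nonnegative, and $\Gamma\mathbf 1\le2\tau$ gives $\|\Gamma\|\prec1$.

\emph{Step 1: the noise.} For any vector $x$, any scalars or vectors $g_j$, and any values of the phases,
\begin{equation}
\sum_k\|\zeta^kx\|^2\prec\epsilon\|x\|^2,\qquad
\sum_k\|\zeta^ke_i\|^2\prec\epsilon^2,\qquad
\sum_k\Big\|\sum_j\zeta^k_{ij}g_j\Big\|^2\prec\epsilon\max_j\|g_j\|^2 .
\label{noise}
\end{equation}
For the first bound, write the first term of $\zeta^k$ as $2\re(w\Delta\bar R\Delta)$ with $\Delta={\rm diag}(R_{ik})_{i\ne k}$. Both terms then give $\|\zeta^kx\|^2\prec\epsilon\sum_iT_{ik}x_i^2$. For the second, use $\sum_{j\ne k}T_{ij}T_{jk}\le T_{ik}+\epsilon^2$, which gives $\|\zeta^ke_i\|^2\prec T_{ik}^2+\epsilon^2T_{ik}$. For the third, use $T_{ik}\le\epsilon$ and unitarity:
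\[
\sum_k\Big\|\sum_{j\ne k}\bar R_{ij}g_jR_{jk}\Big\|^2\le4\sum_jT_{ij}\|g_j\|^2 .
\]

\emph{Step 2: dwell times.} Both $y$ and $\rho$ evolve as
\[
x_i\to x_i+T_{ik}x_k/d_k+\text{a centered term}.
\]
For $y$ the centered term is $-(\zeta^k\tau)_i$, and its partial sums are $\prec\epsilon^{1/2}$. For $\rho$ it is
\[
2\re(wR_{ki}\langle Re_i,Re_k\rangle)+(|w|^2-1/d_k)T_{ik}\rho_k,
\]
and its partial sums are $\prec\epsilon^{1/2}q^{-1/5}\ll1$. Initially $y=1$ and $2y-\rho\ge1$ on $F$. The drift of each of these two functions is nonnegative as long as it is nonnegative on $F_t$. The last two conditions of Eq.~(\ref{boot}) therefore persist. In particular, $\rho_k\prec1$.

\emph{Step 3: the norm and the diagonal.} The increments $X_k=w(Re_k)(Re_k)^T$ of $R$ are centered. By Eq.~(\ref{ward}) and $\rho_k\prec1$, they satisfy $\|\sum_kX_kX_k^*\|\prec1+\|R\|$. Hence $\|R\|\prec q^{-1/20}$. The increments $wR_{ik}^2$ of $R_{ii}$ give $|R_{ii}-S_{ii}|\prec q^{0.49}$. Two more conditions persist, and (i) follows from $(Z^{-1}-S_{FF})^{-1}=Z+ZR_{FF}Z$.

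\emph{Step 4: the rows.} Let $\Psi_{ij}$ be the accumulated sum of the terms $T_{ik}T_{kj}/d_k$ in Eq.~(\ref{update}). Define $U=\Gamma T^\circ$ and $\Phi=T^\circ\Gamma T^\circ$. The columns of $U$ have norm $\prec\epsilon$. So do its rows, because $U_{kj}=(T^\circ+\Phi)_{kj}/(1-P_{kk})$.

The matrix $T^\circ+\Phi$ is $T^\circ$ closed on $F_t$, in the sense of Eq.~(\ref{closing}), with the values $1/(1-P_{kk})$ in place of $z_k$. Since closings compose, it is invariant under the noiseless part of Eq.~(\ref{update}). The resolvent identity then shows that one closing changes $\Phi+\Psi$, on the remaining ports, by
\[
U^T\zeta^k+(1+U)^T\zeta^kU+(1+U)^T\zeta^k\Gamma'\zeta^k(1+U).
\]
Here $\Gamma'$ is the new value of $\Gamma$, and $\|\Gamma'\|\prec1$ because $\|\zeta^k\|\prec\epsilon^{1/2}$.

Apply this increment to $e_i$. The first two terms are centered. By the third and first bounds of Eq.~(\ref{noise}), they satisfy Eq.~(\ref{freedman}) with $v\prec\epsilon^{3/2}$. The last term is $(1+U)^T\zeta^kx_k$ with $\sum\|x_k\|^2\prec\epsilon^2$. It has the same $v$, since $\|\sum\zeta^kx_k\|^2\le\|\sum(\zeta^k)^2\|\sum\|x_k\|^2$.

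Negative entries of $\Phi$ come only from the diagonal of $T^\circ$ and have row norm $\prec\epsilon^2$. Consequently, $\Psi$ is bounded entrywise by the initial value $\Phi_0$, up to an error of row norm $\prec\epsilon^{3/2}$.

Given the order, $R_{ij}$ is a martingale whose increments have predictable bounds with squares summing to at most $C\Lambda\Psi_{ij}$. Azuma's inequality, with a union bound over dyadic values of $\Psi_{ij}$, gives
\[
T_{ij}\le2P_{ij}+C\Lambda^2(\Psi_{ij}+q/|V|)
\]
outside an event of probability $q^{-Cb}e^{-\Lambda}$. The rows of $\Phi_0$ have norm $\prec q^{1/2}$, so the first condition of Eq.~(\ref{boot}) persists.

Write $(1-P_{FF})^{-1}$ as the time integral of its semigroup and cut the integral at $(K\Lambda)^2$. By Lemma~\ref{choice}(a), $P^\circ+\Phi_0\le eY$ up to an error of norm $e^{-c\Lambda}$. Lemma~\ref{choice}(d) now bounds the sum in (ii) by $Cq\Lambda^8/K+q^{1.4}$, which proves (ii).

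\emph{Step 5: the energy.} We now use all open ports and functions $u,v$ supported in $A\cap3\Omega$. The range is at most $CLq^{-1/5}$, whereas $\varphi$ varies on the scale $L'/\Lambda\ge L/q$. Lemma~\ref{choice}(c) gives $\|u\|^2\le e^{3\Lambda}\|u\|_*^2$. Edges longer than $L'/\Lambda$ therefore contribute at most $e^{-\Lambda}\|u\|_*^2$ to the sums below. On all other edges $\varphi_i$ and $\varphi_j$ are comparable. Also $\tilde d_k=\sum_{j\ne k}T_{kj}\varphi_j/\varphi_k$ differs from $d_k$ by less than $q^{1/2}$.

By Eq.~(\ref{update}), closing $k$ replaces $\cE_\varphi^T$ by its minimum over $u_k$, plus the form
\[
X_k(u,v)=4\re\Big(w\sum_{i\ne k}\varphi_iv_iR_{ik}\Theta_{ik}\Big)+\Big(|w|^2-\frac1{\tilde d_k}\Big)J_k(u,v),
\]
where
\[
\Theta_{ik}=\sum_{j\ne k}\varphi_j\bar R_{ij}(u_i-u_j)R_{jk},\qquad
J_k(u,v)=\sum_{i,j\ne k}\varphi_i\varphi_jT_{ik}T_{kj}(u_i-u_j)(v_i-v_j).
\]
No $X_k$ involves a variable that has already been eliminated. Thus $\cE_\varphi^T$ is exactly the minimum of $\cE_\varphi+\Xi$ over the closed variables, where $\Xi$ is the accumulated sum of the $X_k$. Our last stopping condition is $|\Xi(u,u)|\le q^{1/5}\|u\|_*^2$ for all $u$. It implies $\cE^T_\varphi(u)\le2\|u\|_*^2$.

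Unitarity now gives $\sum_{i,k}|\Theta_{ik}|^2\le C\|u\|_*^2$, and inserting $u_k$ between $u_i$ and $u_j$ gives $\sum_kJ_k(u,u)\le C\|u\|_*^2$. By Lemma~\ref{choice}(c), both $\sum_{i\ne k}\varphi_i^2T_{ik}v_i^2$ and $J_k(v,v)$ are $\prec\epsilon\|v\|_*^2$. The Cauchy--Schwarz inequality yields
\[
\sum_k\sup_{\|v\|_*=1}X_k(u,v)^2\prec\epsilon\|u\|_*^2,\qquad\Big|\sum_k\EE X_k(u,u)\Big|\prec q^{1/2}\|u\|_*^2 .
\]
Equation (\ref{freedman}), used in the metric $\|\cdot\|_*$, gives $\|\Xi\|\prec q^{0.24}$. So the last condition persists too. Statement (iii) follows from Lemma~\ref{choice}(b) and from $\sum_{W\cap Q_0}u_i^2\le C\|u\|'^{\,2}_\Omega$.
\end{proof}

\subsection{One scaling step}

In a large sample, Lemma~\ref{onebox} is bound to fail somewhere. There we \emph{freeze} the ports: they stay open but cease to be active. Removing ports from $A$ preserves (S1)--(S3). To keep the frozen phases random, we base each decision on finitely many binary digits of $\arg z_k/2\pi$. A phase is revealed completely only when its port is closed. If a failure occurs near the probe, we \emph{give up} the probe, delete it from (S1), and continue.

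\begin{lemma}\label{step}
Let a regular system have independent, uniform and uninspected active phases. Each active port can be kept, closed or frozen so that (S1)--(S3) hold with $q'=q^{1+a}$, $\gamma'=c\gamma$, $\theta/2$ in place of $\theta$, and the new parameters $\ell',N',h',L'$. The phases of the kept ports remain uninspected.

Freezing occurs only in failed blocks of side $L'$. A block fails with probability at most $e^{-\sqrt\Lambda}$, independently for blocks more than $10L'$ apart. The probe is given up if its block fails; otherwise $S_{oo}$ changes by at most $q^{2/5}$.
\end{lemma}

\begin{proof}
Tile space by blocks and inspect $\lceil2\Lambda\rceil$ digits of each phase in $A\setminus W$. For a given block, consider every $\Omega$ such that $3\Omega$ meets it, and every intersection $F$ of $(A\setminus W)\cap3\Omega$ with a union of blocks. The block passes if, for each such pair, some phases with the inspected digits satisfy the conclusions of Lemma~\ref{onebox}. There are at most $q^{-Cb}$ pairs, which gives the probability bound.

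Two closings of $S$ are related by
\begin{equation}
R-R_1=R(Z-Z_1)R_1 .
\label{two}
\end{equation}
So, in a block that passes, the true phases satisfy the same conclusions up to changes of $R$ of norm $e^{-\Lambda}$. Freeze all active ports of the failed blocks, and close the set $F$ of the other ports of $A\setminus W$.

Put $M=Z^{-1}-S_{FF}$. Lemma~\ref{onebox}(i) gives $\|Mv\|\ge cq^{1/10}\|v\|$ for $v$ supported in a box of side $L'$. Take a partition $\sum f_\alpha^2=1$ subordinate to such boxes, with bounded overlap and ${\rm Lip}f_\alpha\le C/L'$. Averaging the commutator with $\sum\pm f_\alpha$ over random signs gives
\[
\sum_\alpha\|[S,f_\alpha]v\|^2\le C(L/L')^2\|v\|^2 .
\]
Hence $\|M^{-1}\|\le Cq^{-1/10}$ globally. The new range is at most $CLq^{-1/5}\le L'$, which is (S3).

Finally, compare the closings of $F$ and of $F\cap3\Omega$ by Eq.~(\ref{two}). Columns within $L'/2$ of $\Omega$ differ by at most $e^{-\Lambda}$, and elsewhere $\varphi\le e^{-\Lambda/2}$. This gives (S1) and the bound on $S_{oo}$. For (S2), apply Lemma~\ref{onebox}(iii) to $u1_{3\Omega}$. Changing the closing and dropping the edges that leave $3\Omega$ costs at most $Ce^{-\Lambda/2}\sum_{3\Omega}u_i^2$, which is less than $q\|u\|'^{\,2}_{3\Omega}$. If all blocks meeting $3\Omega$ have failed, then $u=0$ there and nothing needs to be proved.
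\end{proof}

\subsection{Removal of frozen ports}

Frozen ports can be closed once their number is small on the current scale. We first close the few active ports that would feel this strongly, as in the clearing procedure of Ref.~\cite{openai26}.

\begin{lemma}\label{clean}
Let the system be regular with $\theta/2$ in place of $\theta$, and put $x=q^{-1/100}$. Assume that the active phases are uniform and uninspected. Assume that the frozen phases have prior densities in $[1/2,3/2]$ and at most $x$ inspected digits. Group the frozen ports into clusters by linking those within distance $Lx^5$.

There is a procedure that closes each cluster of at most $x$ ports with probability at least $1-e^{-cx}$, independently for different clusters. It inspects $\lceil5x^2\rceil$ digits of their phases and none of the ports that stay active. Afterwards (S1)--(S3) hold with $q'=1/x$, $\gamma'=\gamma/2$, $L'=Lx^7$ and the same cells. The probe is given up if a frozen port lies within $L'$ of it; otherwise $S_{oo}$ changes by at most $q$.
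\end{lemma}

\begin{proof}
We treat each cluster $B$ as if it were alone, and combine the results at the end. Put $\beta=e^{-6x^2}$. In terms of the current matrix, define
\[
{\cal D}=1+\beta-S_{BB}S_{BB}^*,\qquad\lambda_i=S_{Bi}^*{\cal D}^{-1}S_{Bi}.
\]
As long as an active port $k$ within $Lx^4$ of $B$ has $\lambda_k>1/x$, close it. Allow at most $x^6$ such closings.

Closing $k$ adds $wS_{Bk}S_{Bk}^T$ to $S_{BB}$. Write $\det{\cal D}$ as the determinant of the Hermitian matrix with diagonal blocks $\sqrt{1+\beta}$ and off-diagonal block $S_{BB}$. That matrix changes by rank two, and the symmetry of $S$ gives
\[
\frac{\det{\cal D}_{\rm new}}{\det{\cal D}}=\frac{|1-z_k\alpha|^2-(1+\beta)|z_k|^2\lambda_k^2}{|1-z_kS_{kk}|^2},\qquad
\alpha=S_{kk}+S_{Bk}^TS_{BB}^*{\cal D}^{-1}S_{Bk}.
\]
The ratio is positive for all $|z_k|\le1$, so $|\alpha|<1$. Its logarithm, averaged over the circle, is therefore at most $-\lambda_k^2/4$. But $\ln\det{\cal D}$ is confined to an interval of length $7x^3$. From any state, the expected number of further closings is thus at most $28x^5$. By repeated use of Markov's inequality, the cap is reached with probability at most $e^{-cx}$.

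On the at most $x^6$ ports closed so far, the off-diagonal part of the original $S$ has norm at most $x^6q^{1/4}\ll\gamma$. The inverse in Eq.~(\ref{closing}) is then at most $C/\gamma$. The range stays below $Lx$, and each remaining active column changes by at most $Cx^3q^{1/4}/\gamma\le x^{-1/2}$. If the cap is not reached, all active ports, including the distant ones, now have $\lambda_i\le1/x$.

In that case, inspect the digits on $B$. We close $B$ if some phases with these digits give $\|(Z^{-1}-S_{BB})^{-1}\|\le e^{2x^2}$. The true phases then give at most $\beta^{-1/2}$. The conditional densities are at most $3\cdot2^x$, so each successive pivot of $Z^{-1}-S_{BB}$ exceeds $4^{-x}$ in modulus except with probability $C2^{-x}$. When all pivots do, the inverse is at most $2^x4^{x^2}\le e^{2x^2}$. Hence the test fails with probability at most $e^{-cx}$.

To estimate the effect of closing $B$ on an active column $i$, put $s=S_{Bi}$ and $y=(1-S_{BB}Z)^{-1}s$. By unitarity, the squared change of the column is at most
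\[
\|y\|^2-\|S_{BB}Zy\|^2\le2|\langle y,s\rangle| .
\]
Moreover, $\|s\|^2\le2\lambda_i$ and $\langle y,{\cal D}y\rangle\le2\re\langle y,s\rangle+\|s\|^2$. The Cauchy--Schwarz inequality gives $|\langle y,s\rangle|^2\le\lambda_i(2|\langle y,s\rangle|+2\lambda_i)$, and so $|\langle y,s\rangle|\le3\lambda_i$.

Now perform the closings of all clusters together. The inverse belonging to one cluster is at most $e^{Cx^2}$, and the coupling between different clusters has norm at most $e^{-x^4}$. Their effects therefore add, up to an error $e^{-x^3}$ in norm, and each is confined to within $2Lx^4$ of its cluster with the same accuracy.

Let $\delta_i$ be the squared norm of column $i$ of $S_{\rm new}\oplus0-S$. We have shown that $\delta_i\le C/x$ on the active ports, which gives (S1). The change due to one cluster has rank at most $Cx^6$, so $\sum_{i\in3\Omega}\delta_i\le Cx^6$. By Eq.~(\ref{box1}),
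\[
\cE_{3\Omega}(u)\le2\cE^{\rm new}_{3\Omega}(u)+8\sum_{i\in3\Omega}\delta_iu_i^2\le2\cE^{\rm new}_{3\Omega}(u)+\frac Cx\|u\|_{3\Omega}^2,
\]
which gives (S2).

For (S3), let ${\rm Lip}f\le1/Lx^7$. Each cluster has diameter at most $Lx^6$. Using cutoffs of width $Lx^4$, change $f$ into a function $\tilde f$ that is constant within $2Lx^4$ of each cluster, with $|f-\tilde f|\le C/x$ and ${\rm Lip}\tilde f\le C/Lx^5$. Conjugation by $e^{\tilde f}$ changes $S$ by at most $Cx^{-5}$, and it changes the rows and columns of the closed ports by at most $e^{-x^3}$. The conjugated closed matrix therefore has norm $1+O(1/x)$.
\end{proof}

\subsection{Iteration}

We can now prove Theorem~\ref{criterion}. An \emph{epoch} consists of $J$ applications of Lemma~\ref{step} followed by one of Lemma~\ref{clean}. We fix $J$ so that $r=(1+a)^J/100\ge7b$. The parameter at the start of epoch $j$ obeys $q_{j+1}=q_j^r$, and Lemma~\ref{clean} is used with $x=1/q_{j+1}$.

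Put $L_j=q_j^{-b}$. A scaling step multiplies $L$ by at most $q^{-2}$, so an epoch multiplies it by at most $q_{j+1}^{-200/a-7}$. It multiplies $\gamma$ by a constant, and each step multiplies $N$ by at least $\Lambda$. For small $q_0$, the inequalities $L\le L_j$ and $\gamma\ge q_j^{a/2}$ thus hold at the start of every epoch, and the system stays regular throughout. Fewer than $x$ digits of any frozen phase have been inspected when Lemma~\ref{clean} is invoked.

Let $\delta_j=L_{j+1}^{-10}$ and $\delta=\delta_0/2$. Each phase law is a mixture of the uniform law, with weight $1-\delta_0$, and of a law with density in $[1/2,3/2]$. Freeze at the outset the ports that draw from the second component. We claim that, for any $s$ sites more than $L_j^2$ apart,
\begin{equation}
{\rm Prob}(\text{all $s$ carry frozen ports at the start of epoch }j)\le\delta_j^s .
\label{sparse}
\end{equation}
This is clear for $j=0$. A port is frozen after epoch $j$ only if one of three events occurs within distance $CL_{j+1}$ of it:
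\begin{itemize}
\item A block fails during the epoch.
\item The procedure of Lemma~\ref{clean} fails for its cluster.
\item More than $x$ ports were frozen at the start of the epoch.
\end{itemize}
The first two events have conditional probability less than $\delta_{j+1}/3$ each. In the third case, $x\ge L_j^7$ implies that $\lceil2r\rceil$ of these ports are more than $L_j^2$ apart. Summing over their positions gives $(CL_{j+1}^3\delta_j)^{2r}\le\delta_{j+1}/3$. For sites more than $L_{j+1}^2$ apart, we assign a cause to each site and condition in chronological order. The bounds then multiply, which proves Eq.~(\ref{sparse}).

The probability that the probe is ever given up is at most $\sum_jCL_{j+1}^3\delta_j<1/4$. Otherwise $S_{oo}$ changes in total by at most $2q_0^{2/5}$. Since $A$ is finite, we can take $j$ so large that no frozen port remains with probability at least $3/4$, and that $|A|q_j^{1/4}\ll q_j^a$. Closing all remaining active ports then changes $S_{oo}$ by at most $C|A|q_j^{1/2-a}$, which is as small as we wish. This proves Theorem~\ref{criterion}.

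\section{Localization transition of elastic waves}

From here on, constants may depend on $c_p$, $c_s$ and $\omega_0$.

\subsection{Elastic Green's tensor and the initial scale}

Let $G^0(\lambda)=(D-\lambda)^{-1}$ and $E=\omega_0^2$. The shear and compressive shells $|\mathbf d|^2=E/c_{s,p}^2$ have positive Gaussian curvature because $E/c_{s,p}^2<4$ \cite{shaban01}. For $|\lambda-E|\le C\mu$ and $\im\lambda>0$, stationary phase gives
\begin{equation}
G^0(\mathbf r;\lambda)=\frac{A_s(1-\Pi_s)}{c_s^2|\mathbf r|}e^{i\mathbf k_s\cdot\mathbf r}+\frac{A_p\Pi_p}{c_p^2|\mathbf r|}e^{i\mathbf k_p\cdot\mathbf r}+O\big(|\mathbf r|^{-2}+\mu|\ln\mu|\big).
\label{green}
\end{equation}
Here $|\mathbf r|$ is the Euclidean length, $\mathbf k_{s,p}$ are the points of the shells with normal $\mathbf r/|\mathbf r|$, and $\Pi=\mathbf d\,\mathbf d^*/|\mathbf d|^2$ is evaluated at these points. The amplitudes $A_{s,p}$ are nonzero analytic functions of the direction. The last error term arises because the spectral density of $G^0(\mathbf r)$ has an energy derivative bounded uniformly in $\mathbf r$ near $E$, again by stationary phase.

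We must exclude destructive interference of the two waves. For a diagonal element $\alpha\alpha$, take $\mathbf r$ perpendicular to the axis $\alpha$; only the shear term survives. For an off-diagonal element, take $\mathbf r$ along $(1,1,1)$. The two terms then have moduli
\[
\frac1{12\pi(c_s^2-E/6)|\mathbf r|}\quad\text{and}\quad\frac1{12\pi(c_p^2-E/6)|\mathbf r|},
\]
which differ. By analyticity, the moduli differ in almost every direction, for each of the nine elements.

Now put
\[
q=\eta^{4/a},\qquad p=q^{10},\qquad\mu=\eta p,\qquad\ell=\lfloor1/(\mu\ln^2p)\rfloor .
\]
For small $\eta$, Eq.~(\ref{green}) implies that, for any index $i$ in a box of side $2\ell$,
\begin{equation}
|G^0_{ij}(\lambda)|\ge c/\ell\quad\text{for at least 95\% of the indices $j$ of the box.}
\label{most}
\end{equation}

To construct $X$, take a torus whose side is a multiple of $\ell$ of order $p^{-3}$, and visit its indices in random order. An index is \emph{blocked} if it lies within $1/q$ of an accepted one. Accept each unblocked index with probability $p$, and extend the accepted set periodically.

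\begin{lemma}\label{initial}
With probability tending to one as $\eta\to0$, the set $X$ has the following property. For $|E-\omega_0^2|<p^{20}$, any finite $A\subset X$ and any probe, the matrix (\ref{smatrix}) is regular with parameter $q$, $\gamma=q^{a/2}$, $h=2\ell$ and $L=q^{-30}$.
\end{lemma}

\begin{proof}
Work first on the torus at $E=\omega_0^2$. The symbol $\lesssim$ hides powers of $|\ln p|$, and we use Eq.~(\ref{freedman}) with $\ln^2p$ as its parameter. Let $g=G^0_{ii}(E+i0)$. We start from the uniform effective potential $\sigma=-i\mu/(1-i\eta g)$, with Green's matrix $G^e=(D-E+\sigma)^{-1}$. On visiting an index, we change its potential to $-i\eta$ if it is accepted and to zero otherwise. Let $V$ and $G$ be the current potential and Green's matrix.

\emph{Norm estimate.} Matrix concentration was applied to weak scattering in a similar way in Ref.~\cite{black25}. The Fourier multiplier ${\cal J}=|G^e|^{1/2}$ satisfies $\|{\cal J}\|^2\lesssim1/\mu$ and $\|{\cal J}e_k\|\lesssim1$. The accepted set is contained in a Bernoulli set of density $p$. The matrix Chernoff inequality \cite{tropp12}, applied to this set and to its shifts in position and axis, gives
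\[
\|{\cal J}1_X{\cal J}\|\lesssim1/\eta,\qquad\|{\cal J}1_{\rm blocked}{\cal J}\|\lesssim q^{-3}/\eta .
\]
The mean change of the potential is $O(\eta\mu)$ at an unblocked index and $O(\mu)$ at a blocked one. So ${\cal J}(V-\sigma){\cal J}$ satisfies Eq.~(\ref{freedman}) with $v\lesssim\sqrt\eta$. The Born series then gives, at all times,
\begin{equation}
G=G^e+{\cal J}{\cal O}{\cal J},\qquad\|{\cal O}\|\lesssim\sqrt\eta .
\label{born}
\end{equation}
In particular, $|G_{ij}|\lesssim1$, $\sum_k|G_{ik}|^2\lesssim1/\mu$, and the same sum over blocked $k$ is $\lesssim q^{-3}/\eta$.

\emph{Single entries.} Follow each pair $i,j$ more than $1/q$ apart until just before another index is accepted within $1/q$ of $i$ or $j$. Follow each diagonal pair $i,i$ in the same way, but only until $i$ is visited. We stop at the first violation of $|G_{ij}-G^e_{ij}|\le\sqrt q$ on the followed pairs. By Eq.~(\ref{green}), the followed off-diagonal entries are at most $2\sqrt q$ before the stop.

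A visit to $k$ that changes the potential by $\Delta$ changes $G_{ij}$ by $-t_kG_{ik}G_{kj}$, where $t_k=\Delta/(1+\Delta G_{kk})$. At an unblocked index, our choice of $\sigma$ gives
\[
|\EE t_k|\lesssim\eta^2p\sqrt q+p\mu,\qquad\EE|t_k|^2\lesssim\eta^2p .
\]
Unblocked indices more than $1/q$ from $i$ and $j$ thus contribute $v\lesssim\sqrt{\eta q}$ to Eq.~(\ref{freedman}). Blocked indices and nearby rejected ones have $|t_k|\lesssim\mu$ and contribute $v\lesssim pq^{-3}$. Accepting $i$ or $j$ itself changes the entry by $\lesssim\eta\sqrt q$. The total is much less than $\sqrt q$, so no stop occurs. Hence $|S_{ij}|\le4\eta\sqrt q$ for distinct ports, and unitarity gives (S1).

\emph{Range.} Equation (\ref{born}) gives $\|G\|\le C/\mu$. The period is much larger than $1/\mu$, so a partition of unity transfers this bound to $\ZZ^3$. Since $\|e^fDe^{-f}-D\|\le C\,{\rm Lip}f$, the matrix $G$ decays on the scale $C/\mu$. This gives (S3), and it shows that the entries on the torus and on $\ZZ^3$ agree up to exponentially small errors.

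\emph{Connectivity.} The blocked fraction of any cell is $O(pq^{-3})$. By scalar concentration, $X$ contains a fraction $p(1+o(1))$ of each cell and of each set in Eq.~(\ref{most}). Let $N\simeq3p\ell^3$ be the largest number of ports in a cell.

By Eq.~(\ref{born}), $\sum_{j\in X}|G_{ij}-G^e_{ij}|^2\lesssim1$. Only $\lesssim\ell^2=o(N)$ ports $j$ can therefore lose half of the lower bound (\ref{most}). So each port has $P_{ij}\ge c\eta^2/\ell^2$ for at least 90\% of the ports of its box. We call such pairs \emph{strong}.

Any two ports of the box have at least 80\% of its ports as common strong neighbors. Inserting these neighbors gives
\[
\frac1N\sum_{i,j\in X\cap\Omega}(u_i-u_j)^2\le\frac{C\ell^2}{\eta^2N}\cE_\Omega(u)\le\frac{C\ln^2p}{\eta}\cE_\Omega(u).
\]
The $o(N)$ slots in excess of the ports add only $o(1)\|u\|_\Omega^2$ to $\cR_\Omega$. This proves (S2) with $\gamma=\eta^2$. A shift of $E$ by $p^{20}$ changes $S$ by less than $p^{17}$ in norm, which all the estimates tolerate.
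\end{proof}

\subsection{Extended states}

Fix such a set $X$, the interval $I=\{|E-\omega_0^2|<p^{20}\}$, and a port $o$. Shrink $I$ so that the phase densities satisfy the hypothesis of Theorem~\ref{criterion}. For $\im\lambda>0$, let $s_n(\lambda)=1+2i\eta G_{oo}(\lambda)$ be computed with the potentials $1/\chi_k(\lambda)$ at the ports $k\ne o$ within distance $n$ of $o$, and with $-i\eta$ at all other ports. This function is analytic and bounded by one.

Before closing, $1-|S_{oo}|^2\ge c\gamma\gg q^{1/3}$. Theorem~\ref{criterion} therefore gives
\[
\EE\big(1-|s_n(E+i0)|^2\big)\ge c\gamma\qquad\text{for all $n$ and all $E\in I$.}
\]
The function $\EE(1-|s_n(\lambda)|^2)$ is superharmonic, so it is at least $c\gamma$ times the harmonic measure of $I$ at $\lambda$. The potentials are uniformly bounded at fixed $\lambda$. By the resolvent identity, $s_n$ converges to $s=(1+i\eta g_o)/(1-i\eta g_o)$, where $g_o$ is the Green's function at $o$ of the true medium with that one resonator detached. Let $\lambda$ approach the real axis. For almost every $E\in I$ we find $|s(E+i0)|<1$, that is $0<\im g_o(E+i0)<\infty$, with positive probability.

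Let $\mu_k$ be the spectral measure of $\psi_k$ and ${\cal F}_k$ its Borel transform. Then
\[
{\cal F}_o=\frac{f}{1+\kappa_of},\qquad f=g_o-\frac1{m_o\lambda}.
\]
The event that $0<\im{\cal F}_k(E+i0)<\infty$ for some $k$ thus has positive probability. It is invariant under the periods of $X$, so its probability is one.

Condition on the masses. The $\psi_k$ are orthogonal, and the $\kappa_k$ are independent with densities. In this setting Jak\v si\'c and Last \cite{jl00} prove that, if the cyclic subspaces of $\psi_k$ and $\psi_l$ are almost surely not orthogonal, then $\mu_k$ and $\mu_l$ are almost surely equivalent. The element $\langle\psi_k,H^n\psi_l\rangle$ is a polynomial in the stiffnesses with constant term $(D^n)_{kl}$. For a pair obeying Eq.~(\ref{most}), this term is nonzero for some $n$, and such pairs connect all of $X$. Hence all the $\mu_k$ are equivalent, and each has a positive density almost everywhere on $I$.

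The singular part of $\mu_k$ in $I$ is carried by the set where $0<\im{\cal F}_k(E+i0)<\infty$ fails. This set has zero length and does not depend on $\kappa_k$. The average of $\mu_k$ over $\kappa_k$ is absolutely continuous \cite{sw86}, so the singular part vanishes almost surely. On the orthogonal complement of the cyclic subspaces, $H$ acts as $D\oplus0$, which is absolutely continuous on $I$. This proves Theorem~\ref{main}(i).

\subsection{Localized states}

This part follows the fractional-moment method \cite{am93}. For $E>12c_p^2+1$ we have $|G^0_{ij}(E)|\le Ce^{-c|i-j|}$ uniformly in $E$. Also $t<1/3$ in Eq.~(\ref{chi}), so the density of $\chi_k(E)$ is at most $2\eta$.

Let ${\cal M}={\rm diag}(\chi_k)+G^0_{XX}$. In any finite restriction, averaging over $\chi_i$ gives $\EE|({\cal M}^{-1})_{ii}|^{1/2}\le C\sqrt\eta$. For $j\neq i$,
\[
({\cal M}^{-1})_{ij}=-({\cal M}^{-1})_{ii}\sum_{l\ne i}G^0_{il}\,({\cal M}_{(i)}^{-1})_{lj},
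\]
where ${\cal M}_{(i)}$ omits the index $i$ and is independent of $\chi_i$. For small $\eta$, iteration gives $\EE|({\cal M}^{-1})_{ij}|^{1/2}\le Ce^{-c|i-j|}$ uniformly in the restriction. By Fatou's lemma and passage to a subsequence, the equation ${\cal M}f=-e_k/\kappa_k$ almost surely has an exponentially decaying solution on $X$.

Give the host the displacement $-G^0f$ and the mass $j$ the displacement $-f_j/m_jE$. Direct substitution shows that the corresponding vector $v$ solves $(H-E)v=\psi_k$. It is square summable because $1/m_j$ almost surely grows at most polynomially. Thus, almost surely,
\[
\int\frac{d\mu_k(E')}{(E'-E)^2}<\infty\qquad\text{for almost every }E>12c_p^2+1 .
\]
By the Simon--Wolff theorem \cite{sw86}, this makes $\mu_k$ pure point in that range for almost every $\kappa_k$. The complement of the cyclic subspaces carries no spectrum there. Finally, the spectrum in this range is nonempty because $\sup_k\kappa_k/m_k=\infty$ almost surely. This proves Theorem~\ref{main}(ii).

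\subsection{Comparison between elastic and scalar waves}

The vector character of the wave enters the proof only at the initial scale. There we had to show that shear and compressive amplitudes do not cancel and that resonators of all three orientations are coupled to each other. Beyond that scale the medium is described by a symmetric unitary matrix, as a scalar medium with time-reversal symmetry would be, and Sec.~\ref{sec:scaling} cannot distinguish the two. This agrees with the numerical conclusion of Ref.~\cite{sb18}.

The dimension, in contrast, is used at every step. Thinning the ports by a factor $K^2$ lets the intensity spread over $K^3$ cells, so the number of ports per cell grows by a factor $K$. In two dimensions this gain is absent.

\section{Conclusions}

We proved that a stable 3D solid with three polarizations, two wave speeds and independent resonant disorder has extended modes in one frequency range and localized modes in another. Its spectral type must therefore change between $\omega_0$ and $(12c_p^2+1)^{1/2}$. The existence of an Anderson transition for vector elastic waves, previously inferred from finite samples and finite times, thus holds as a theorem in the infinite medium for any $c_p/c_s>1$.

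The result has limits. Our model is not identical to either model of Ref.~\cite{sb18}, and the proof uses dilute resonators with nearly Lorentzian compliances. The window $I$ is narrow, and the admissible $\eta$ are far from practical values. We neither locate the mobility edge nor show that it is unique, and the value of the critical exponent remains a numerical result.

\begin{thebibliography}{99}

\bibitem{anderson58} P.W. Anderson, Absence of Diffusion in Certain Random Lattices, Phys. Rev. \textbf{109}, 1492 (1958).

\bibitem{hu08} H. Hu, A. Strybulevych, J.H. Page, S.E. Skipetrov, and B.A. van Tiggelen, Localization of Ultrasound in a Three-Dimensional Elastic Network, Nature Phys. \textbf{4}, 945 (2008).

\bibitem{skip14} S.E. Skipetrov and I.M. Sokolov, Absence of Anderson Localization of Light in a Random Ensemble of Point Scatterers, Phys. Rev. Lett. \textbf{112}, 023905 (2014).

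\bibitem{sb18} S.E. Skipetrov and Y.M. Beltukov, Anderson Transition for Elastic Waves in Three Dimensions, arXiv:1803.10134.

\bibitem{john83} S. John, H. Sompolinsky, and M.J. Stephen, Localization in a Disordered Elastic Medium Near Two Dimensions, Phys. Rev. B \textbf{27}, 5592 (1983).

\bibitem{mossa26} S. Mossa, G. Ruocco, and W. Schirmacher, Classical Versus Quantum Anderson Localization in Disordered Systems, arXiv:2606.28262.

\bibitem{klein04} A. Klein and A. Koines, A General Framework for Localization of Classical Waves: II. Random Media, Math. Phys. Anal. Geom. \textbf{7}, 151 (2004).

\bibitem{ammari26} H. Ammari, X. Fu, W. Jing, J. Qiu, and A. Uhlmann, Anderson Localisation in Infinite and Finite Resonator Crystals with Long-Range Interactions, arXiv:2611.03286.

\bibitem{feng26} X. Feng, P. Li, and W. Wu, Anderson Localization in Periodic Elastic Systems with Random Perturbations, arXiv:2609.14410.

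\bibitem{openai26} OpenAI, Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three, preprint (2026), github.com/openai/math.

\bibitem{gao26} Y. Gao, Quantum Diffusion at Fixed Weak Disorder in the Three-Dimensional Anderson Model, arXiv:2612.44282.

\bibitem{lloyd69} P. Lloyd, Exactly Solvable Model of Electronic States in a Three-Dimensional Disordered Hamiltonian, J. Phys. C \textbf{2}, 1717 (1969).

\bibitem{brouwer95} P.W. Brouwer, Generalized Circular Ensemble of Scattering Matrices for a Chaotic Cavity with Nonideal Leads, Phys. Rev. B \textbf{51}, 16878 (1995).

\bibitem{tropp11} J.A. Tropp, Freedman's Inequality for Matrix Martingales, Electron. Commun. Probab. \textbf{16}, 262 (2011).

\bibitem{kyng16} R. Kyng and S. Sachdeva, Approximate Gaussian Elimination for Laplacians: Fast, Sparse, and Simple, in \textit{Proceedings of FOCS} (2016), p. 573.

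\bibitem{shaban01} W. Shaban and B. Vainberg, Radiation Conditions for the Difference Schr\"odinger Operators, Appl. Anal. \textbf{80}, 525 (2001).

\bibitem{black25} A. Black, R. Drogin, and F. Hern\'andez, Self-Consistent Equations and Quantum Diffusion for the Anderson Model, preprint (2025).

\bibitem{tropp12} J.A. Tropp, User-Friendly Tail Bounds for Sums of Random Matrices, Found. Comput. Math. \textbf{12}, 389 (2012).

\bibitem{jl00} V. Jak\v si\'c and Y. Last, Spectral Structure of Anderson Type Hamiltonians, Invent. Math. \textbf{141}, 561 (2000).

\bibitem{sw86} B. Simon and T. Wolff, Singular Continuous Spectrum under Rank One Perturbations and Localization for Random Hamiltonians, Commun. Pure Appl. Math. \textbf{39}, 75 (1986).

\bibitem{am93} M. Aizenman and S. Molchanov, Localization at Large Disorder and at Extreme Energies: An Elementary Derivation, Commun. Math. Phys. \textbf{157}, 245 (1993).

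\end{thebibliography}
\end{document}
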